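\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\HS}{\mathrm{HS}}

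\title[Stability of the isoembolic inequality]{Gromov--Hausdorff and intrinsic flat stability of Berger's isoembolic inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berger's isoembolic inequality says that a closed Riemannian $n$-manifold with injectivity radius at least $\pi$ has at least the volume of the unit sphere, and that only the unit sphere attains this value. Croke proved in 1988 that near equality the manifold is homeomorphic to a sphere. Must its metric also be almost round? We show that it must, in every dimension and with no assumption on the curvature: if the relative volume excess $\eps$ is small, then the Gromov--Hausdorff and intrinsic flat distances to the unit sphere are at most $C(n)\eps^{1/(2n+2)}$. One step of the proof resembles the ``volume above, distance below'' strategy by which Cabrera Pacheco, Graf and Perales obtained stability of the positive mass theorem for asymptotically hyperbolic graphs.
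\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Few sharp inequalities in Riemannian geometry hold for all closed manifolds with no condition on the curvature. One of them is the isoembolic inequality of Berger \cite{Berger}. Let $\omega_n$ denote the volume of the unit sphere $\bS^n$. Then every closed connected Riemannian manifold $(M^n,g)$ satisfies
\begin{equation}\label{eq-Berger}
\vol(M)\ \geq\ \omega_n\Big(\frac{\inj(M)}{\pi}\Big)^n,
\end{equation}
and equality holds only for round spheres. The proof rests on the Berger--Kazdan inequality, which was found in the solution of the Blaschke conjecture for spheres \cite[Appendices D and E]{Besse}. (A proof of the full Blaschke conjecture has recently been announced in \cite{OAI}.) The survey of Croke and Katz \cite{CK} describes the history of \eqref{eq-Berger} and of its local versions.

The equality case raises a stability problem: is a manifold that almost attains equality in \eqref{eq-Berger} close to a round sphere? The topological side of this problem is classical. Croke's lower bound for the volume of balls \cite{Croke80} makes the manifolds with $\inj\geq\pi$ and bounded volume a Gromov--Hausdorff precompact class, for which Yamaguchi \cite{Yam} and Grove, Petersen and Wu \cite{GPW} proved finiteness theorems. Croke \cite{Croke88} showed that almost equality in \eqref{eq-Berger} forces $M$ to be homeomorphic to $\bS^n$. These results do not identify the limit metrics. A limit is a priori only a metric space, and Berger's rigidity argument, which uses Jacobi fields, does not apply to it. Without a lower Ricci bound one cannot appeal to the convergence theorems of Anderson and Cheeger \cite{AC} or Colding \cite{Colding} either. To our knowledge, the metric side of the problem has remained open.

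A similar lack of curvature control occurs in the stability problem for the positive mass theorem. Cabrera Pacheco, Graf and Perales \cite{CGP} overcame it for a class of asymptotically hyperbolic graphs by combining two one-sided estimates. A differential inequality for the areas of level sets, which goes back to Huang and Lee \cite{HL} and Cabrera Pacheco \cite{Cab}, bounds the volume from above. The graph structure bounds distances from below. By the work of Allen, Perales and Sormani \cite{APS,AP}, the first bound then forces the second to be almost an equality for most pairs of points. A similar pair of quantities appears in \eqref{eq-Berger}, whose two sides are precisely a volume and a lower bound for distances. After scaling, we work with the following class.

\begin{definition}\label{def-class}
For $n\geq2$ and $\eps>0$, let $\cB_n(\eps)$ be the class of smooth, closed, connected Riemannian $n$-manifolds $(M,g)$ such that
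\begin{enumerate}[(1)]
\item $\inj(M)\geq\pi$;
\item $\vol(M)\leq(1+\eps)\,\omega_n$.
\end{enumerate}
\end{definition}

We write $d$ for the distance of $M$, and $g_{\bS}$ and $d_{\bS}$ for the metric tensor and the distance of $\bS^n$. Our first theorem solves the stability problem.

\begin{thm}\label{thm-GH}
For each $n\geq2$ there are $\eps_0,C>0$, depending only on $n$, with the following property. If $0<\eps\leq\eps_0$ and $M\in\cB_n(\eps)$, then there is a $C^1$ map $\Phi\colon M\to\bS^n$ such that
\begin{enumerate}[(i)]
\item $\Phi$ is a homotopy equivalence and $\Lip(\Phi)\leq C$;
\item $|d_{\bS}(\Phi(x),\Phi(y))-d(x,y)|\leq C\eps^{\frac1{2n+2}}$ for all $x,y\in M$;
\item $\int_M|\Phi^*g_{\bS}-g|^2\,d\!\vol\leq C\eps$.
\end{enumerate}
In particular, $d_{GH}(M,\bS^n)\leq C\eps^{\frac1{2n+2}}$.
\end{thm}

No part of $M$ has to be removed. We also obtain stability in the intrinsic flat distance $d_{\mathcal F}$ of Sormani and Wenger \cite{SW}, together with an estimate for the volume measure in the total variation norm $\|\cdot\|$.

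\begin{thm}\label{thm-IF}
In the setting of Theorem \ref{thm-GH}, the manifold $M$ is orientable, and for either orientation
\[
d_{\mathcal F}\big((M,d,[[M]]),(\bS^n,d_{\bS},[[\bS^n]])\big)\leq C\eps^{\frac1{2n+2}},
\qquad
\|\Phi_\sharp\vol_M-\vol_{\bS^n}\|\leq C\eps^{\frac12}.
\]
\end{thm}

Our last result concerns scalar curvature. Green \cite{Green} proved that a closed manifold with average scalar curvature at least $n(n-1)$ has $\inj\leq\pi$, with equality only for $\bS^n$. Richard \cite[Question 0.3]{Richard} asks whether a manifold with $\Scal\geq n(n-1)$ and injectivity radius close to $\pi$ is close to $\bS^n$ in some sense. Tuschmann and Wiemeler \cite[Corollary 1.4]{TW} obtained a differentiable sphere theorem under additional bounds on the diameter and on $|\nabla\Ric|$, which together imply a lower Ricci bound. They expected a lower Ricci bound to suffice \cite[Remark 1.9]{TW}. We confirm this in the case of the sphere.

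\begin{thm}\label{thm-Green}
Let $n\geq2$ and $\Lambda>0$. Let $(M_j,g_j)$ be closed connected $n$-manifolds with
\[
\int_{M_j}\Scal\,d\!\vol\geq n(n-1)\vol(M_j),\qquad \inj(M_j)\to\pi,\qquad \Ric\geq-\Lambda g_j.
\]
Then $\vol(M_j)\to\omega_n$, the manifold $M_j$ is diffeomorphic to $\bS^n$ for large $j$, and $M_j\to\bS^n$ in the Gromov--Hausdorff and intrinsic flat senses. For $n=2$ the Ricci bound can be omitted.
\end{thm}

Let us explain the roles of the two conditions in Definition \ref{def-class}. The convergence theorems of \cite{APS,AP} require an almost distance non-increasing diffeomorphism onto the model space. No such map is available here, but a similar mechanism applies to the triangle inequality instead. Condition (1) gives a differential inequality for the area elements of distance spheres. Together with (2), it shows that the distance between two random points of $M$ is distributed almost as on $\bS^n$. Condition (1) also gives
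\[
d(x,\gamma(0))+d(x,\gamma(\pi))\geq\pi
\]
for every point $x$ and every unit speed geodesic $\gamma$. Since the mean distance is almost $\pi/2$, this is almost an equality for most pairs $(x,\gamma)$. Thus $\cos d(x,\gamma(t))$ is almost antiperiodic. The distribution of distances shows next that this function almost attains equality in Wirtinger's inequality, so it is close to a combination of $\cos t$ and $\sin t$. We deduce that the integral operator with kernel $\cos d$ is close to a multiple of a projection of rank $n+1$. Its eigenfunctions give the map $\Phi$.

Several ingredients have precedents. The differential inequality yields a logarithmic variant of the Berger--Kazdan inequality and of Croke's estimates for average volumes \cite{Croke84}. Showing that $\cos d$ is almost trigonometric along most geodesics is the strategy of Colding \cite{Colding}, and mapping to the sphere by $n+1$ eigenfunctions is that of Petersen \cite{Pet99}. Both rely on $\Ric\geq n-1$ through Bochner's formula, which we replace by Wirtinger's inequality. Averaging a one-dimensional inequality over the geodesic flow is also the method of Croke's eigenvalue estimate \cite{Croke80} and a step in Burago and Ivanov's proof of the Hopf conjecture \cite{BI}.

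Section \ref{sec-back} fixes notation and recalls known facts. In Section \ref{sec-prelim} we prove the volume estimates, the estimates along geodesics and the spectral estimate. The three theorems are proved in Section \ref{sec-proofs}. Two standard constructions used there are carried out in Appendix \ref{sec-app}.

\section{Background}\label{sec-back}

We first describe the measures and polar coordinates used throughout, and then recall what we need about the intrinsic flat distance. The letters $C$ and $c$ denote positive constants that may change from line to line. Unless indicated otherwise they depend only on $n$.

\subsection{The geodesic flow and polar coordinates}

Let $M^n$ be closed and connected, with $n\geq 2$ and $\inj(M)\geq\pi$. Put $\mu=\vol/\vol(M)$. Let $\lambda_y$ be the uniform probability measure on the unit sphere $S_yM$, and let $\lambda=\int\lambda_y\,d\mu(y)$ be the normalized Liouville measure on $SM$. For $v\in SM$ let $\gamma_v$ be the geodesic with initial velocity $v$. The geodesic flow $v\mapsto\gamma_v'(t)$ preserves $\lambda$. In particular, if $v$ has law $\lambda$, then $\gamma_v(t)$ has law $\mu$ for each $t$.

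Fix a parallel orthonormal frame of the normal bundle of $\gamma_v$, and let $\mathcal R(t)$ be the symmetric matrix of the Jacobi operator in this frame. Let $A_v(s,t)$ be the $(n-1)\times(n-1)$ matrix solution of
\[
\partial_t^2A+\mathcal R(t)A=0,\qquad A(s,s)=0,\qquad \partial_tA(s,s)=I,
\]
and put $J(v,t)=\det A_v(0,t)$. The function $J$ is smooth and positive on $SM\times(0,\pi)$, and
\begin{equation}\label{eq-shift}
\det A_v(s,t)=J(\gamma_v'(s),t-s).
\end{equation}
In the polar coordinates $(v,t)\mapsto\gamma_v(t)$ on $B(y,\pi)\setminus\{y\}$, the volume measure is $\omega_{n-1}J\,d\lambda_y\,dt$.

The distance between two random points of $\bS^n$ has the law
\[
d\sigma=\frac{\omega_{n-1}}{\omega_n}\sin^{n-1}t\,dt\quad\text{on }(0,\pi).
\]
With $\kappa=\frac1{n+1}$ we have
\begin{equation}\label{eq-moments}
\int t\,d\sigma=\frac\pi2,\qquad\int\cos^2t\,d\sigma=\kappa,\qquad\int\sin t\cos t\,d\sigma=0.
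\end{equation}
If we set
\[
q(v,t)=\frac{J(v,t)}{\sin^{n-1}t},\qquad\theta=\frac{\omega_n}{\vol(M)},
\]
then in polar coordinates
\begin{equation}\label{eq-polar}
d\mu=\theta q\,d\lambda_y\,d\sigma\quad\text{on }B(y,\pi).
\end{equation}

To pass from most points to all points we use the following bound.

\begin{thm}[{Croke \cite[Proposition 14]{Croke80}}]\label{thm-Croke}
There is $c(n)>0$ such that every closed Riemannian $n$-manifold satisfies $\vol B(x,r)\geq c(n)r^n$ for all $x\in M$ and $0<r\leq\inj(M)/2$.
\end{thm}

The next example shows that Definition \ref{def-class} does not imply a lower curvature bound, however small $\eps$ is.

\begin{example}
Fix $\eps>0$. For small $\tau>0$ choose a smooth function $\psi\geq0$ supported in $(\tau,2\tau)$ with integral $\eps/2$, and put
\[
f(r)=\sin r+\int_0^r\psi(s)\sin(r-s)\,ds.
\]
For $r\geq2\tau$ we have $f(r)=a\sin(r-r_0)$, where $a>1$, $r_0>0$ and $(a,r_0)\to(1+\eps/2,0)$ as $\tau\to0$. Double the disk $dr^2+f^2d\phi^2$, $r\leq\pi/2+r_0$, along its boundary. This gives a smooth sphere with curvature $1-\psi/f\leq1$. As $\tau\to0$, its minimum curvature tends to $-\infty$ and its area tends to $4\pi(1+\eps/2)$.

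The equator and the closed meridians are longer than $2\pi$. Along any other closed geodesic, the normal part of the rotation field is a nonzero Jacobi field that vanishes at the highest and lowest points. Conjugate points are at least $\pi$ apart along a geodesic, so such a geodesic has length at least $2\pi$. By Klingenberg's lemma $\inj\geq\pi$. Hence the surface belongs to $\cB_2(\eps)$ for small $\tau$.
\end{example}

\subsection{Integral currents and intrinsic flat distance}

We use the currents of Ambrosio and Kirchheim \cite{AK}. A compact oriented Riemannian $m$-manifold $N$ defines an integral current $[[N]]$ with mass $\vol(N)$ and boundary $[[\partial N]]$. If $H$ is a Lipschitz map from $N$ to a complete metric space, then $H_\sharp[[N]]$ is an integral current and
\begin{equation}\label{eq-push}
\partial H_\sharp[[N]]=H_\sharp[[\partial N]],\qquad\mass(H_\sharp[[N]])\leq\Lip(H)^m\vol(N).
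\end{equation}
A Lipschitz map $\Phi\colon N_1\to N_2$ between closed connected oriented $m$-manifolds satisfies $\Phi_\sharp[[N_1]]=\deg(\Phi)[[N_2]]$.

The intrinsic flat distance \cite{SW} between two such manifolds is the infimum of $\mass(U)+\mass(V)$ over all distance preserving maps $\iota_i\colon N_i\to Z$ into a complete metric space, and all integral currents $U$, $V$ in $Z$ with
\[
\iota_{2\sharp}[[N_2]]-\iota_{1\sharp}[[N_1]]=U+\partial V.
\]

\section{Preliminary results}\label{sec-prelim}

This section contains the main estimates. We work with the truncated distance and its cosine,
\[
\rho=\min\{d,\pi\},\qquad k(x,y)=\cos\rho(x,y).
\]
The function $\rho$ is a metric on $M$, and $k$ is $1$-Lipschitz in each variable.

\subsection{Volume estimates}

The first two statements use only $\inj(M)\geq\pi$. Define the smooth function
\[
u(t)=\frac1{n-1}\int_{SM}\log J(v,t)\,d\lambda(v),\qquad0<t<\pi.
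\]

\begin{lemma}\label{lem-ODE}
For $0<t<\pi$,
\[
-u''(t)\ \geq\ \int_{SM}J(v,t)^{-\frac2{n-1}}\,d\lambda(v)\ \geq\ e^{-2u(t)}.
\]
\end{lemma}

\begin{proof}
Fix $v$, let $0<t-s<\pi$, and write $A=A_v(s,t)$ and $B=-\partial_sA$. A prime denotes $\partial_t$. The matrix $B$ solves the Jacobi equation in $t$, and differentiating $A(s,s)=0$ gives $B(s,s)=I$. Wronskians of solutions are constant in $t$, so evaluating at $t=s$ gives
\[
A^TA'-A'^TA=0,\qquad A^TB'-A'^TB=-I.
\]
Therefore
\[
(A^{-1}B)'=A^{-1}A^{-T}\big(A^TB'-A^TA'A^{-1}B\big)=A^{-1}A^{-T}\big(A^TB'-A'^TB\big)=-A^{-1}A^{-T}.
\]
Since $\partial_s\log\det A=-\tr(A^{-1}B)$, the arithmetic-geometric mean inequality yields
\[
\partial_t\partial_s\log\det A=\tr(A^{-1}A^{-T})\geq(n-1)(\det A)^{-\frac2{n-1}}.
\]
By \eqref{eq-shift} and the invariance of $\lambda$, we have $\int\log\det A_v(s,t)\,d\lambda=(n-1)u(t-s)$. Integrating the last display over $SM$ and setting $s=0$ proves the first inequality. The second is Jensen's inequality.
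\end{proof}

We compare $u$ with solutions of the corresponding equation that blow up in finite time, as in Ahlfors' proof of the Schwarz lemma \cite{Ahlfors}.

\begin{prop}\label{prop-compare}
For $0<t<\pi$ we have $u(t)\geq\log\sin t$. Consequently
\begin{equation}\label{eq-q}
\int_{SM}\log q(v,t)\,d\lambda(v)\geq0\qquad\text{and}\qquad\int_{SM}q(v,t)\,d\lambda(v)\geq1.
\end{equation}
\end{prop}

\begin{proof}
Let $0<a<\pi/2$ and $\beta=\pi/(\pi-2a)$. On $(a,\pi-a)$ the function
\[
u_a(t)=\log\big(\beta^{-1}\sin(\beta(t-a))\big)
\]
solves $u_a''=-e^{-2u_a}$ and tends to $-\infty$ at both ends. Thus $u-u_a$ attains its minimum at an interior point. At that point Lemma \ref{lem-ODE} gives
\[
0\leq u''-u_a''\leq e^{-2u_a}-e^{-2u},
\]
so the minimum is nonnegative. Letting $a\to0$ we get $u\geq\log\sin t$, which is the first inequality in \eqref{eq-q}. The second follows by Jensen's inequality.
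\end{proof}

Integrating \eqref{eq-polar} and using \eqref{eq-q} gives $\theta\leq1$, which is Berger's inequality. For the rest of this section we assume that $M\in\cB_n(\eps)$ with $\eps\leq1$, so that
\[
(1+\eps)^{-1}\leq\theta\leq1.
\]
Let $\nu_y$ be the image of the probability measure $\lambda_y\otimes\sigma$ under $(v,t)\mapsto\gamma_v(t)$. On the unit sphere $\nu_y=\mu$ for all $y$.

\begin{coro}\label{cor-volume}
For every continuous $h\colon[0,\pi]\to\R$,
\begin{equation}\label{eq-law}
\Big|\iint h(\rho(x,y))\,d\mu(x)\,d\mu(y)-\int h\,d\sigma\Big|\leq\eps\,(\max h-\min h).
\end{equation}
Moreover,
\begin{equation}\label{eq-TV}
\int_M\|\mu-\nu_y\|^2\,d\mu(y)\leq4\eps.
\end{equation}
\end{coro}

\begin{proof}
By \eqref{eq-polar} and \eqref{eq-q}, the law of $\rho$ under $\mu\otimes\mu$ is at least $\theta\sigma$. It therefore equals $\theta\sigma+(1-\theta)\sigma'$ for a probability measure $\sigma'$ on $[0,\pi]$. Since $1-\theta\leq\eps$, this proves \eqref{eq-law}.

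By \eqref{eq-polar}, the density $p_y$ of $\nu_y$ with respect to $\mu$ is $(\theta q)^{-1}$ on $B(y,\pi)$ and zero elsewhere. Put
\[
\alpha_y=\int\sqrt{p_y}\,d\mu=\iint\sqrt{\theta q}\,d\lambda_y\,d\sigma.
\]
The Cauchy--Schwarz inequality gives $\alpha_y\leq1$ and
\[
\|\mu-\nu_y\|^2=\Big(\int|1-\sqrt{p_y}|\,(1+\sqrt{p_y})\,d\mu\Big)^2\leq(2-2\alpha_y)(2+2\alpha_y)\leq8(1-\alpha_y).
\]
By Jensen's inequality and \eqref{eq-q},
\[
\int\alpha_y\,d\mu(y)\geq\sqrt\theta\,\exp\Big(\frac12\iint\log q\,d\lambda\,d\sigma\Big)\geq\sqrt\theta\geq1-\frac\eps2.
\]
This proves \eqref{eq-TV}.
\end{proof}

\subsection{Distance estimates along geodesics}

We need a stable form of Wirtinger's inequality for antiperiodic functions. Write
\[
W(f)=\int_0^\pi(f'^2-f^2)\,dt.
\]

\begin{lemma}\label{lem-Wirtinger}
There is a bounded linear functional $b$ on $C^0([0,\pi])$ with the following property. If $f\in C^1([0,\pi])$ and $|f|\leq1$, then $h(t)=f(t)-f(0)\cos t-b(f)\sin t$ satisfies
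\[
\max h^2+\int_0^\pi h'^2\,dt\ \leq\ C\big(W(f)+\pi|f(0)+f(\pi)|\big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $m=\frac12(f(0)+f(\pi))$. The function $f-m$ takes opposite values at $0$ and $\pi$. It thus extends to a Lipschitz function on $\R$ that changes sign under translation by $\pi$, and its Fourier series contains only odd frequencies. Write
\[
f-m=a\cos t+b\sin t+r,\qquad b=b(f)=\frac2\pi\int_0^\pi(f-m)\sin t\,dt,
\]
where $r$ contains only frequencies $\geq3$. Then
\[
\frac89\int_0^\pi r'^2\,dt\leq W(r)=W(f-m)=W(f)+2m\int_0^\pi f\,dt-\pi m^2,
\]
and so
\[
\frac89\int_0^\pi r'^2\,dt+\pi m^2\leq W(f)+\pi|f(0)+f(\pi)|.
\]
Since $r(t+\pi)=-r(t)$, we also have $2\max|r|\leq\int_0^\pi|r'|\,dt$. The lemma follows because $h=m(1-\cos t)+r-r(0)\cos t$.
\end{proof}

For fixed $x$, the function $k_x=k(x,\cdot)$ is smooth on $B(x,\pi)$, where $|\nabla k_x|=\sin\rho(x,\cdot)$. If $d(x,y)\geq\pi$, then $0\leq k_x(z)-k_x(y)\leq\frac12d(y,z)^2$ for all $z$, so $k_x$ has zero differential at $y$. Hence $k_x\in C^1(M)$ and $|\nabla k_x|=\sin\rho(x,\cdot)$ everywhere. For $x\in M$ and $v\in SM$ put $f_{x,v}(t)=k(x,\gamma_v(t))$, and define $h_{x,v}$ by
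\begin{equation}\label{eq-decomp}
f_{x,v}(t)=k(x,\gamma_v(0))\cos t+b(f_{x,v})\sin t+h_{x,v}(t),\qquad0\leq t\leq\pi.
\end{equation}
On $\bS^n$ the law of cosines says that $h_{x,v}=0$. The next proposition is the step in which the upper volume bound turns the lower distance bound into an approximate equality.

\begin{prop}\label{prop-cosine}
We have
\[
\int_M\int_{SM}\Big(\max h_{x,v}^2+\int_0^\pi(h_{x,v}')^2\,dt\Big)\,d\lambda(v)\,d\mu(x)\leq C\eps.
\]
\end{prop}

\begin{proof}
Since $\inj(M)\geq\pi$, we have $\rho(\gamma_v(0),\gamma_v(\pi))=\pi$. Therefore
\[
e(x,v):=\rho(x,\gamma_v(0))+\rho(x,\gamma_v(\pi))-\pi\geq0.
\]
Under $\mu\otimes\lambda$, both $(x,\gamma_v(0))$ and $(x,\gamma_v(\pi))$ have law $\mu\otimes\mu$. So \eqref{eq-law} and \eqref{eq-moments} give $\iint e\,d\lambda\,d\mu\leq2\pi\eps$. Moreover,
\[
|f_{x,v}(0)+f_{x,v}(\pi)|=\big|\cos\rho(x,\gamma_v(0))-\cos\big(\pi-\rho(x,\gamma_v(\pi))\big)\big|\leq e(x,v).
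\]
Thus
\begin{equation}\label{eq-anti}
\iint|f_{x,v}(0)+f_{x,v}(\pi)|\,d\lambda\,d\mu\leq2\pi\eps.
\end{equation}

Next, the mean of $\langle\nabla k_x,v\rangle^2$ over $S_yM$ is $\frac1n\sin^2\rho(x,y)$. The invariance of $\lambda$ therefore gives
\[
\iint W(f_{x,v})\,d\lambda\,d\mu=\pi\iint\Big(\frac1n\sin^2\rho-\cos^2\rho\Big)\,d\mu\,d\mu.
\]
By \eqref{eq-moments}, the function $\frac1n\sin^2t-\cos^2t$ has $\sigma$-mean zero, and its oscillation is at most $2$. Hence the right side is at most $2\pi\eps$ by \eqref{eq-law}. Integrating Lemma \ref{lem-Wirtinger} and using this bound and \eqref{eq-anti} finishes the proof.
\end{proof}

\subsection{The cosine kernel}

Let $K$ be the operator on $L^2(\mu)$ with kernel $k$. It is self-adjoint and Hilbert--Schmidt. Recall that the Hilbert--Schmidt norm of an integral operator is the $L^2(\mu\otimes\mu)$ norm of its kernel.

\begin{lemma}\label{lem-idempotent}
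We have $\|K^2-\kappa K\|_{\HS}^2\leq C\eps$ and $\big|\|K\|_{\HS}^2-\kappa\big|\leq\eps$.
\end{lemma}

\begin{proof}
The second statement is \eqref{eq-law} for $h=\cos^2$. The kernel of $K^2$ is
\[
k_2(x,y)=\int k(x,z)k(z,y)\,d\mu(z).
\]
Replacing $\mu$ by $\nu_y$ changes this integral by at most $\|\mu-\nu_y\|$. For $v\in S_yM$ and $0\leq t\leq\pi$ we have $k(\gamma_v(t),y)=\cos t$. So by \eqref{eq-decomp} and \eqref{eq-moments},
\begin{align*}
\int k(x,z)k(z,y)\,d\nu_y(z)&=\iint f_{x,v}(t)\cos t\,d\sigma\,d\lambda_y\\
&=\kappa\,k(x,y)+\iint h_{x,v}(t)\cos t\,d\sigma\,d\lambda_y.
\end{align*}
Consequently
\[
|k_2(x,y)-\kappa\,k(x,y)|^2\leq2\|\mu-\nu_y\|^2+2\int_{S_yM}\max h_{x,v}^2\,d\lambda_y(v).
\]
Now integrate in $x$ and $y$, and use \eqref{eq-TV} and Proposition \ref{prop-cosine}.
\end{proof}

\begin{prop}\label{prop-F}
If $\eps\leq\eps_0(n)$, there are maps $F,G\colon M\to\R^{n+1}$ of class $C^1$ such that
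\begin{equation}\label{eq-rep}
F(y)=\int k(x,y)G(x)\,d\mu(x),\qquad|G|+|F|+|dF|\leq C.
\end{equation}
The function $E(x,y)=k(x,y)-\langle F(x),F(y)\rangle$ satisfies
\begin{equation}\label{eq-sup}
\max|E|\leq C\eps^{\frac1{2n+2}},
\end{equation}
and we have
\begin{equation}\label{eq-norm}
\int(|F|-1)^2\,d\mu\leq C\eps.
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi_i$ be an orthonormal basis of eigenfunctions of $K$, with eigenvalues $\kappa_i$. Let $P$ be the orthogonal projection onto the span of those with $\kappa_i>\kappa/2$. For such $i$ we have $|\kappa_i-\kappa|\leq\frac2\kappa|\kappa_i^2-\kappa\kappa_i|$. For all other $i$ we have $|\kappa_i|\leq\frac2\kappa|\kappa_i^2-\kappa\kappa_i|$. Lemma \ref{lem-idempotent} therefore gives
\begin{equation}\label{eq-proj}
\|K-\kappa P\|_{\HS}^2\leq C\eps.
\end{equation}
Since $\|P\|_{\HS}^2=\operatorname{rank}P$, the second part of that lemma now gives
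\[
\big|\kappa\sqrt{\operatorname{rank}P}-\sqrt\kappa\big|\leq C\sqrt\eps.
\]
The rank is an integer, so it equals $1/\kappa=n+1$ if $\eps_0$ is small.

Number the eigenfunctions so that $\varphi_0,\dots,\varphi_n$ span the range of $P$, and set
\[
F=\sqrt\kappa\,(\varphi_0,\dots,\varphi_n),\qquad G=\sqrt\kappa\,(\varphi_0/\kappa_0,\dots,\varphi_n/\kappa_n).
\]
For $i\leq n$, the identity $\varphi_i=\kappa_i^{-1}K\varphi_i$ shows that $\varphi_i$ is $C^1$, with $|\varphi_i|\leq2/\kappa$ and $|\nabla\varphi_i|\leq2/\kappa$. This proves \eqref{eq-rep}.

The function $E$ is the kernel of $K-\kappa P$, so $\iint E^2\,d\mu\,d\mu\leq C\eps$ by \eqref{eq-proj}. There is $L=L(n)$ such that $|E|\leq L$ and $E$ is $L$-Lipschitz in each variable. Suppose that $|E(x,y)|=m>0$, and put $r=m/(4L)\leq1/4$. Then $|E|\geq m/2$ on $B(x,r)\times B(y,r)$. By Theorem \ref{thm-Croke} and $\vol(M)\leq2\omega_n$, this set has measure at least $c\,m^{2n}$. Hence $m^{2n+2}\leq C\eps$, which is \eqref{eq-sup}.

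Finally, $\int k_y^2\,d\nu_y=\kappa$, and so $\big|\|k_y\|_{L^2(\mu)}^2-\kappa\big|\leq\|\mu-\nu_y\|$. The function $\langle F(y),F(\cdot)\rangle$ has $L^2(\mu)$ norm $\sqrt\kappa\,|F(y)|$ and differs from $k_y$ by $E(y,\cdot)$. Therefore
\[
\big||F(y)|-1\big|\leq C\big(\|\mu-\nu_y\|+\|E(y,\cdot)\|_{L^2(\mu)}\big),
\]
and \eqref{eq-norm} follows from \eqref{eq-TV} and \eqref{eq-proj}.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

Besides Proposition \ref{prop-F}, we need two lemmas on maps of small distortion, both proved in Appendix \ref{sec-app}. The first is the usual extension argument for locally contractible spaces, as in \cite{Yam,Pet90}. The second fills in a thin cylinder, as in \cite{APS}.

\begin{lemma}\label{lem-homotopy}
There is $\eta_0(n)>0$ with the following property. Let $M^n$ be closed and connected with $\inj(M)\geq\pi$, and let $0<\eta\leq\eta_0$. Let $\Phi\colon M\to\bS^n$ be a continuous map with $\eta$-dense image such that $|d_{\bS}(\Phi(x),\Phi(y))-\rho(x,y)|\leq\eta$ for all $x,y$. Then $\Phi$ is a homotopy equivalence.
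\end{lemma}

\begin{lemma}\label{lem-filling}
Let $M^n$ be closed, connected and oriented, and let $L\geq1$ and $\eta>0$. Let $\Phi\colon M\to\bS^n$ be an $L$-Lipschitz map of degree $\pm1$ such that $|d_{\bS}(\Phi(x),\Phi(y))-d(x,y)|\leq\eta$ for all $x,y$. Then
\[
d_{\mathcal F}(M,\bS^n)\leq(1+L)^{n+1}\,\eta\,\vol(M).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-GH}]
Put $\delta=\eps^{1/(2n+2)}$. We decrease $\eps_0(n)$ finitely many times during the proof. Taking $x=y$ in \eqref{eq-sup} gives $\big||F|^2-1\big|\leq C\delta$, so we may assume that $|F|\geq1/2$. Define $\Phi=F/|F|$. This map is $C^1$ and $C$-Lipschitz, and
\begin{equation}\label{eq-Gram}
|\langle\Phi(x),\Phi(y)\rangle-\cos\rho(x,y)|\leq C\delta\qquad\text{for all }x,y\in M.
\end{equation}
Since $\arccos$ is H\"older continuous with exponent $1/2$,
\begin{equation}\label{eq-coarse}
|d_{\bS}(\Phi(x),\Phi(y))-\rho(x,y)|\leq C\sqrt\delta.
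\end{equation}

\emph{Proof of (i).} We show that the image of $\Phi$ is $C\sqrt\delta$-dense. Fix $x\in M$ and put $p=\Phi(x)$. For $v\in S_xM$ put $Y(v)=\Phi(\gamma_v(\pi/2))$. By \eqref{eq-Gram},
\[
|\langle Y(v),p\rangle|\leq C\delta,\qquad|Y(v)+Y(-v)|^2\leq C\delta.
\]
Project $Y(v)-Y(-v)$ onto $p^\perp$ and normalize it. This gives a continuous odd map $\xi$ from $S_xM$ to the unit sphere of $p^\perp$, with $|\xi(v)-Y(v)|\leq C\sqrt\delta$. Both spheres have dimension $n-1$, so $\xi$ is onto by the Borsuk--Ulam theorem. For $0\leq t\leq\pi$, expanding the square and applying \eqref{eq-Gram} to the points $x$, $\gamma_v(\pi/2)$ and $\gamma_v(t)$ gives
\[
|\Phi(\gamma_v(t))-p\cos t-Y(v)\sin t|^2\leq C\delta.
\]
Every point of $\bS^n$ has the form $p\cos t+\xi(v)\sin t$, which proves the density. By \eqref{eq-coarse} and Lemma \ref{lem-homotopy}, $\Phi$ is a homotopy equivalence. In particular it is onto.

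\emph{Proof of (ii).} Suppose that one of the numbers $d(x,y)$ and $d_{\bS}(\Phi(x),\Phi(y))$ lies in $I=[\pi/4,3\pi/4]$. By \eqref{eq-coarse}, both lie in $[\pi/5,4\pi/5]$ and $\rho(x,y)=d(x,y)$. Then \eqref{eq-Gram} gives
\begin{equation}\label{eq-middle}
|d_{\bS}(\Phi(x),\Phi(y))-d(x,y)|\leq C_1\delta
\end{equation}
for some $C_1=C_1(n)$. We reduce all other cases to this one.

Let $X$ be one of the spaces $M$, $\bS^n$, and let $X'$ be the other. We say that a point of $M$ and its image under $\Phi$ correspond to each other. Since $\Phi$ is onto, each point of either space corresponds to some point of the other. We claim that if $x,y\in X$ correspond to $x',y'\in X'$ and $d_X(x,y)\leq3\pi/2$, then
\begin{equation}\label{eq-oneside}
d_{X'}(x',y')\leq d_X(x,y)+2C_1\delta.
\end{equation}
If $d_X(x,y)\geq\pi/4$, divide a minimizing geodesic from $x$ to $y$ into at most two pieces with lengths in $I$, and apply \eqref{eq-middle} to each piece. If $d_X(x,y)<\pi/4$, then $d_{X'}(x',y')\leq\pi/3$ by \eqref{eq-coarse}. Prolong a minimizing geodesic from $x'$ to $y'$ by the length $\pi/4$, to a point $z'$. It remains minimizing because $\inj(X')\geq\pi$. Let $z\in X$ correspond to $z'$. Both $d_{X'}(x',z')$ and $d_{X'}(y',z')$ lie in $I$, so
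\begin{align*}
d_{X'}(x',y')&=d_{X'}(x',z')-d_{X'}(y',z')\\
&\leq d_X(x,z)-d_X(y,z)+2C_1\delta\leq d_X(x,y)+2C_1\delta.
\end{align*}
This proves \eqref{eq-oneside}. Taking $X=\bS^n$ gives one half of (ii), and shows that $\diam(M)\leq\pi+2C_1\delta\leq3\pi/2$. Taking $X=M$ then gives the other half. The Gromov--Hausdorff bound follows because $\Phi$ is onto.

\emph{Proof of (iii).} Multiply \eqref{eq-decomp} by $G(x)$ and integrate in $x$. By \eqref{eq-rep} we obtain
\[
F(\gamma_v(t))=T_v(t)+H_v(t),\qquad T_v(t)=a_v\cos t+b_v\sin t,
\]
where $a_v,b_v\in\R^{n+1}$ have norm at most $C$ and $H_v=\int h_{x,v}\,G(x)\,d\mu(x)$. All of $T_v$, $T_v'$, $H_v$ and $H_v'$ are bounded by $C$. Let $\|\cdot\|_2$ be the norm of $L^2(SM\times[0,\pi],d\lambda\,dt)$. Proposition \ref{prop-cosine} gives
\begin{equation}\label{eq-H}
\|H\|_2+\|H'\|_2\leq C\sqrt\eps.
\end{equation}
Put $Q_v=|T_v|^2-1$. By \eqref{eq-norm}, \eqref{eq-H} and the invariance of $\lambda$, we have $\|Q\|_2\leq C\sqrt\eps$. Each $Q_v$ is a linear combination of $1$, $\cos2t$ and $\sin2t$, and
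\[
|T_v'(t)|^2-1=Q_v(t+\pi/2),\qquad\langle T_v,T_v'\rangle=\tfrac12Q_v'.
\]
So both of these functions have $\|\cdot\|_2$ norm at most $\|Q\|_2$. Using \eqref{eq-H} and the invariance of $\lambda$ again, we get
\[
\int_{SM}\Big(\big(|dF(v)|^2-1\big)^2+\langle F,dF(v)\rangle^2\Big)\,d\lambda(v)\leq C\eps.
\]
Now $|d\Phi(v)|^2=|F|^{-2}|dF(v)|^2-|F|^{-4}\langle F,dF(v)\rangle^2$. Together with \eqref{eq-norm}, \eqref{eq-rep} and $|F|\geq1/2$, this yields
\[
\int_{SM}\big(|d\Phi(v)|^2-1\big)^2\,d\lambda(v)\leq C\eps.
\]
Every symmetric bilinear form $S$ on $T_yM$ satisfies $\int S(v,v)^2\,d\lambda_y\geq\frac2{n(n+2)}|S|^2$. Taking $S=\Phi^*g_{\bS}-g$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-IF}]
By Theorem \ref{thm-GH}(i), $M$ is simply connected, hence orientable, and $\Phi$ has degree $\pm1$. The intrinsic flat estimate follows from Theorem \ref{thm-GH}(ii) and Lemma \ref{lem-filling}.

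Let $\Jac\Phi$ be the absolute value of the Jacobian of $\Phi$. Since $\Phi$ is $C$-Lipschitz,
\[
|\Jac\Phi-1|\leq|(\Jac\Phi)^2-1|\leq C|\Phi^*g_{\bS}-g|.
\]
By Theorem \ref{thm-GH}(iii), the measure $\mathfrak m=\Phi_\sharp(\Jac\Phi\cdot\vol_M)$ therefore satisfies $\|\mathfrak m-\Phi_\sharp\vol_M\|\leq C\sqrt\eps$. Since $\Phi$ is onto, the area formula gives $\mathfrak m\geq\vol_{\bS^n}$. Hence
\[
\|\mathfrak m-\vol_{\bS^n}\|=\mathfrak m(\bS^n)-\omega_n\leq\eps\,\omega_n+C\sqrt\eps,
\]
and the second estimate follows from the triangle inequality.
\end{proof}

For the last theorem it remains to derive the upper volume bound from the scalar curvature. We do so by using Lemma \ref{lem-ODE} with initial data at $t=0$.

\begin{proof}[Proof of Theorem \ref{thm-Green}]
Rescale the metrics by factors tending to $1$ so that $\inj(M_j)=\pi$. For large $j$ we then have $\Ric\geq-2\Lambda g_j$, and the average scalar curvature is $n(n-1)(1-\eta_j)$ with $\limsup\eta_j\leq0$. We first prove that $\vol(M_j)\to\omega_n$. We omit the index $j$ from $u$, $J$, $q$, $\lambda$ and $\mu$, and allow constants to depend on $\Lambda$.

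Put $w=u-\log\sin t$, so that $w\geq0$ by Proposition \ref{prop-compare}. The expansion
\[
t^{1-n}J(v,t)=1-\tfrac16\Ric(v,v)t^2+O(t^3)
\]
shows that $w$ extends smoothly to $t=0$, with $w=\eta_jt^2/6+O(t^3)$ for each fixed $j$. Lemma \ref{lem-ODE} gives
\[
w''\leq\frac{1-e^{-2w}}{\sin^2t}\leq\frac{2w}{\sin^2t}.
\]
The function $z=1-t\cot t$ is positive on $(0,\pi)$, solves $z''=2z/\sin^2t$, and equals $t^2/3+O(t^4)$ near $0$. So $w'z-wz'$ is non-increasing and vanishes at $0$. Hence $w/z$ is non-increasing, and
\[
0\leq w\leq\tfrac12\eta_j\,z.
\]
In particular $w\to0$ locally uniformly on $(0,\pi)$ as $j\to\infty$.

Let $\Gamma(s)=s^{-2/(n-1)}-1+\frac2{n-1}\log s$ for $s>0$. This function is nonnegative, and it is bounded away from zero outside each neighborhood of $s=1$. The first inequality of Lemma \ref{lem-ODE} can be written as
\[
\int_{SM}\Gamma(q(v,t))\,d\lambda(v)\leq2w-w''\sin^2t.
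\]
For any nonnegative $\chi\in C_c^\infty((0,\pi))$, integration by parts gives
\[
\iint\chi\,\Gamma(q)\,d\lambda\,dt\leq\int_0^\pi\big(2\chi-(\chi\sin^2t)''\big)\,w\,dt\longrightarrow0.
\]
Thus for each $a>0$ the $d\lambda\,dt$-measure of $\{|q-1|>a\}$ tends to zero. Bishop's inequality bounds $J$ uniformly on $SM\times(0,\pi)$. It follows that
\begin{equation}\label{eq-L1}
\int_0^\pi\int_{SM}|J-\sin^{n-1}t|\,d\lambda\,dt\to0,
\qquad\text{and so}\qquad
\int\vol B(x,\pi)\,d\mu(x)\to\omega_n.
\end{equation}

Let $N_x=B(x,\pi+2)\setminus B(x,\pi)$. If $\pi/2\leq s<\pi\leq t\leq\pi+2$ and $\gamma_v$ minimizes on $[0,t]$, the monotone form of Bishop's inequality gives $J(v,t)\leq CJ(v,s)$. Average this over $s\in(\pi-\tau,\pi)$, where $0<\tau<1$. By \eqref{eq-L1},
\[
\limsup_{j\to\infty}\int\vol(N_x)\,d\mu(x)\leq\frac C\tau\int_{\pi-\tau}^\pi\sin^{n-1}s\,ds\leq C\tau^{n-1}.
\]
Hence $\int\vol(N_x)\,d\mu\to0$. If $B(x,\pi+2)\neq M_j$, then $N_x$ contains a ball of radius $1$, so $\vol(N_x)\geq c$ by Theorem \ref{thm-Croke}. The set of such $x$ therefore has $\mu$-measure tending to zero, and
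\[
(1-o(1))\vol(M_j)\leq\int\vol B(x,\pi+2)\,d\mu(x)\longrightarrow\omega_n.
\]
With \eqref{eq-Berger} this proves $\vol(M_j)\to\omega_n$. When $n=2$ the same conclusion needs no Ricci bound, because the Gauss--Bonnet theorem gives $(1-\eta_j)\vol(M_j)\leq4\pi$.

Theorem \ref{thm-GH} now provides uniformly Lipschitz homotopy equivalences $M_j\to\bS^n$ whose distortions tend to zero. These properties persist when the rescaling is undone. This gives Gromov--Hausdorff convergence and, by Lemma \ref{lem-filling}, intrinsic flat convergence. Finally, Cheeger and Colding \cite[Theorem A.1.12]{CC} proved that closed $n$-manifolds with a uniform lower Ricci bound that converge in the Gromov--Hausdorff sense to a closed smooth Riemannian $n$-manifold are eventually diffeomorphic to it. For $n=2$ the homotopy equivalence suffices.
\end{proof}

\begin{remark}
Three questions are not settled here. First, we do not claim that the exponent $1/(2n+2)$ is optimal. Round spheres of radius slightly larger than $1$ show that it cannot be replaced by a number larger than $1$. Second, Theorem \ref{thm-GH} does not exclude exotic spheres from $\cB_n(\eps)$. Third, for $n\geq3$ we do not know whether the Ricci bound in Theorem \ref{thm-Green} can be dropped. By Theorems \ref{thm-GH} and \ref{thm-IF}, Richard's question has a positive answer as soon as one proves $\limsup\vol(M_j)\leq\omega_n$ without that bound.
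\end{remark}

\appendix

\section{Construction of homotopy inverses and fillings}\label{sec-app}

\subsection{Proof of Lemma \ref{lem-homotopy}}

Triangulate $\bS^n$ by simplices of diameter at most $\eta$. For each vertex $a$ choose $\Psi(a)\in M$ with $d_{\bS}(\Phi(\Psi(a)),a)\leq\eta$. If $a$ and $a'$ are vertices of one simplex, then $\rho(\Psi(a),\Psi(a'))\leq4\eta$. For $4\eta<\pi$ the same bound holds for $d$.

Put $r_0=0$ and $r_m=2(4\eta+r_{m-1})$, and choose $\eta_0$ so small that $r_n+4\eta<\pi$. We extend $\Psi$ over the skeleta so that the image of each $m$-simplex has diameter at most $r_m$. Suppose that this has been done on the $(m-1)$-skeleton, and let $\Delta$ be an $m$-simplex with a vertex $a$. Then $\Psi(\partial\Delta)$ lies in the closed ball of radius $4\eta+r_{m-1}<\pi$ about $\Psi(a)$. This ball is homeomorphic to a closed Euclidean ball, so $\Psi$ extends continuously over $\Delta$ with values in it. This completes the induction.

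If $p$ lies in a simplex with a vertex $a$, then
\begin{align*}
d_{\bS}(\Phi(\Psi(p)),p)&\leq d_{\bS}(\Phi(\Psi(p)),\Phi(\Psi(a)))+d_{\bS}(\Phi(\Psi(a)),a)+d_{\bS}(a,p)\\
&\leq r_n+3\eta<\pi.
\end{align*}
Taking $p=\Phi(x)$ gives $\rho(\Psi(\Phi(x)),x)\leq r_n+4\eta<\pi$ for all $x\in M$. Thus $\Phi\circ\Psi$ and $\Psi\circ\Phi$ move each point by less than the injectivity radius. Both are homotopic to the identity along minimizing geodesics. \qed

\subsection{Proof of Lemma \ref{lem-filling}}

After composing with a reflection we may assume that $\deg\Phi=1$. Extend the distances of $M$ and $\bS^n$ to their disjoint union by
\[
d(x,p)=\eta+\min_{z\in M}\big(d(x,z)+d_{\bS}(\Phi(z),p)\big),\qquad x\in M,\ p\in\bS^n.
\]
The bound on the distortion of $\Phi$ gives the triangle inequality, and $d(x,\Phi(x))=\eta$. The Kuratowski embedding of this compact metric space into a Banach space $Z$ restricts to distance preserving maps $\iota_1\colon M\to Z$ and $\iota_2\colon\bS^n\to Z$.

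Give $N=[0,\eta]\times M$ the product metric and orientation, and define $H\colon N\to Z$ by
\[
H(t,x)=\Big(1-\frac t\eta\Big)\iota_1(x)+\frac t\eta\,\iota_2(\Phi(x)).
\]
Then $\|H(t,x)-H(s,y)\|_Z\leq|t-s|+L\,d(x,y)$, so $\Lip(H)\leq1+L$. By \eqref{eq-push}, the integral current $V=H_\sharp[[N]]$ satisfies
\[
\partial V=\iota_{2\sharp}\Phi_\sharp[[M]]-\iota_{1\sharp}[[M]]=\iota_{2\sharp}[[\bS^n]]-\iota_{1\sharp}[[M]]
\]
and $\mass(V)\leq(1+L)^{n+1}\eta\vol(M)$. \qed

\begin{thebibliography}{99}
\small

\bibitem{Ahlfors} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem{AP} B. Allen and R. Perales, \emph{Intrinsic flat stability of manifolds with boundary where volume converges and distance is bounded below}, arXiv:2006.13030.

\bibitem{APS} B. Allen, R. Perales and C. Sormani, \emph{Volume above distance below}, J. Differential Geom. \textbf{126} (2024), 837--874.

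\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem{AC} M. T. Anderson and J. Cheeger, \emph{$C^\alpha$-compactness for manifolds with Ricci curvature and injectivity radius bounded below}, J. Differential Geom. \textbf{35} (1992), 265--281.

\bibitem{Berger} M. Berger, \emph{Une borne inf\'erieure pour le volume d'une vari\'et\'e riemannienne en fonction du rayon d'injectivit\'e}, Ann. Inst. Fourier (Grenoble) \textbf{30} (1980), no.~3, 259--265.

\bibitem{Besse} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BI} D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. \textbf{4} (1994), 259--269.

\bibitem{Cab} A. J. Cabrera Pacheco, \emph{On the stability of the positive mass theorem for asymptotically hyperbolic graphs}, Ann. Global Anal. Geom. \textbf{56} (2019), 443--463.

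\bibitem{CGP} A. J. Cabrera Pacheco, M. Graf and R. Perales, \emph{Intrinsic flat stability of the positive mass theorem for asymptotically hyperbolic graphical manifolds}, Gen. Relativity Gravitation \textbf{55} (2023).

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below.~I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{Colding} T. H. Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. \textbf{124} (1996), 175--191.

\bibitem{Croke80} C. B. Croke, \emph{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 419--435.

\bibitem{Croke84} C. B. Croke, \emph{Curvature free volume estimates}, Invent. Math. \textbf{76} (1984), 515--521.

\bibitem{Croke88} C. B. Croke, \emph{An isoembolic pinching theorem}, Invent. Math. \textbf{92} (1988), 385--387.

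\bibitem{CK} C. B. Croke and M. G. Katz, \emph{Universal volume bounds in Riemannian manifolds}, Surveys in Differential Geometry VIII (2003), arXiv:math/0302248.

\bibitem{Green} L. W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. (2) \textbf{78} (1963), 289--299.

\bibitem{GPW} K. Grove, P. Petersen and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. \textbf{99} (1990), 205--213; erratum, \textbf{104} (1991), 221--222.

\bibitem{HL} L.-H. Huang and D. A. Lee, \emph{Stability of the positive mass theorem for graphical hypersurfaces of Euclidean space}, Comm. Math. Phys. \textbf{337} (2015), 151--169.

\bibitem{OAI} OpenAI, \emph{The metric Blaschke theorem}, preprint, September 2026, github.com/openai/math.

\bibitem{Pet90} P. Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. \textbf{31} (1990), 387--395.

\bibitem{Pet99} P. Petersen, \emph{On eigenvalue pinching in positive Ricci curvature}, Invent. Math. \textbf{138} (1999), 1--21.

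\bibitem{Richard} T. Richard, \emph{Strengthened injectivity radius bounds for manifolds with positive scalar curvature}, arXiv:2404.09573.

\bibitem{SW} C. Sormani and S. Wenger, \emph{The intrinsic flat distance between Riemannian manifolds and other integral current spaces}, J. Differential Geom. \textbf{87} (2011), 117--199.

\bibitem{TW} W. Tuschmann and M. Wiemeler, \emph{Differentiable stability and sphere theorems for manifolds and Einstein manifolds with positive scalar curvature}, arXiv:1408.3006.

\bibitem{Yam} T. Yamaguchi, \emph{Homotopy type finiteness theorems for certain precompact families of Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{102} (1988), 660--666.

\end{thebibliography}

\end{document}
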